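\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}

\title[Compactifications of affine spaces]{Non-algebraic compactifications of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Starting from a comparison of the period domains of two kinds of anti-canonical pairs, we show that $\CC^n$ has a smooth compactification which is not Moishezon for every $n\ge 3$. For $n\ge 4$ it can be chosen to have no non-constant meromorphic function. The same construction identifies the initial value space of every $q$-Painlev\'e equation with $|q|\neq 1$ with the complement of an elliptic curve in a weak del Pezzo surface.
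\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{compactification} of $\CC^n$ is a connected compact complex manifold $Z$ with a closed analytic subset whose complement is biholomorphic to $\CC^n$. Their study goes back to Hirzebruch's problem list of 1954 \cite{Hi}. Before attempting a classification, one would like to know whether they belong to algebraic geometry at all:
\begin{enumerate}
\item Is $Z$ bimeromorphic to $\PP^n$?
\item Is $Z$ at least Moishezon, that is, does it carry $n$ algebraically independent meromorphic functions?
\item Does $Z$ carry any non-constant meromorphic function?
\end{enumerate}

For $n=2$ all three answers are positive, by Kodaira \cite{Ko} and Morrow \cite{Mo}. For $n\ge3$ much is known under additional hypotheses, for instance that $Z$ is K\"ahler, that $b_2(Z)=1$, or that the boundary is smooth. We refer to Brenton--Morrow \cite{BM}, the survey of Peternell--Schneider \cite{PS}, Furushima \cite{Fu} and Li--Zhou \cite{LZ}. Non-projective compactifications appear in this literature, but they are Moishezon. As far as we know, the three questions have remained open for every $n\geq 3$.

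Our approach comes from the work of Lee--Lin \cite{LL} on gravitational instantons. They build an anti-canonical pair from the periods of the holomorphic $2$-form on its interior, and they show that these periods can be prescribed freely. An $\mathrm{ALH}^{\ast}$ gravitational instanton is the complement $X$ of an elliptic curve in a weak del Pezzo surface of degree $d$. After a hyperK\"ahler rotation it is also the complement of an $\mathrm{I}_d$-fibre in a rational elliptic surface. The rotation is needed because the period of a fibre must vanish. If we keep the $\mathrm{I}_d$-cycle but give up the fibration, then the periods of $X$ itself become admissible. This suggests that an elliptic curve can be exchanged for a cycle of rational curves without changing the complex structure of the complement. We prove that this is so, in any codimension. The new cycle is homologous to a cycle in the interior. When the interior is $\CC^n$, it is therefore an effective curve homologous to zero, and this obstructs algebraicity.

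The paper is arranged as follows. In \S\ref{subsec:model} we describe a toric model for the exchange, and in \S\ref{subsec:extension} we show that the complex structure of an arbitrary neighborhood extends to this model. In \S\ref{subsec:pairs}--\S\ref{subsec:surj} we compute the periods of the resulting surfaces, and we use the surjectivity theorem of \cite{LL} to determine exactly which surfaces occur. In \S\ref{subsec:hyp} we perform the exchange in the boundary of $\CC^n$ and study the hypersurfaces that survive it. The required elliptic curves are constructed in \S\ref{subsec:construction}, with the help of Appendix \ref{app}, and the proof is concluded in \S\ref{subsec:proof}. Our results are the following.

\begin{thm}[= Theorem \ref{main2}]
The space $\CC^3$ has uncountably many non-isomorphic compactifications of algebraic dimension one. For every $n\ge4$, the space $\CC^n$ has a compactification on which all meromorphic functions are constant. None of these is bimeromorphic to a K\"ahler manifold.
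\end{thm}

\begin{thm}[= Theorem \ref{main1}]
Up to biholomorphism, the complements of smooth anti-canonical curves in weak del Pezzo surfaces of degree $d$ are exactly the interiors of Sakai's surfaces of multiplicative type $A^{(1)}_{d-1}$ with $|q|\ne1$.
\end{thm}

Thus (1) and (2) have negative answers for all $n\ge3$, and (3) has a negative answer for all $n\ge4$. We do not decide (3) for $n=3$. Our examples have $b_2>1$, and they do not address whether a projective compactification must be rational.

Several ingredients have a history. In dimension two our model is part of a parabolic Inoue surface \cite{In}, in its toric description \cite{Od}. Enoki \cite{En} compactified affine line bundles over elliptic curves by cycles, which is the exchange for ruled surfaces. Smoothings of singular Inoue surfaces to rational surfaces were studied by Looijenga \cite{Loo}. Compactifying an end by extending its almost complex structure is an idea we take from Haskins--Hein--Nordstr\"om \cite{HHN}. For $d=4$ and generic parameters, the second theorem is known from the Riemann--Hilbert correspondence for $q$-Painlev\'e VI, see Ohyama--Ramis--Sauloy \cite{ORS} and Joshi--Roffelsen \cite{JR}. Our proof uses no Lax pair. Elliptic curves with normal bundle of degree zero, which we do not treat, are studied in the recent paper \cite{CFSTZ}.

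\section{Exchanging elliptic curves for cycles}

\subsection{The model spaces}\label{subsec:model}
Fix $q\in\CC$ with $0<|q|<1$, and put $E=\CC^*/q^{\ZZ}$. For an integer $d$ and a unipotent matrix $A\in\mathrm{GL}(r,\CC)$, let $N(d,A)$ be the vector bundle on $E$ obtained by dividing $\CC^*\times\CC^r$ by
\[
\gamma(z,v)=(qz,\,z^{-d}Av).
\]
Every line bundle of degree $d>0$ on $E$ is $N(d,1)$ after rescaling $z$. A bundle is called \emph{unipotent} if it is a successive extension of copies of $\OO_E$. By Atiyah's classification \cite{At}, these are the bundles $N(0,A)$. Laurent expansion shows that a homomorphism $N(0,A')\to N(0,A)$ is a constant matrix. Hence unipotent subbundles of $N(0,A)$ correspond to $A$-invariant subspaces of $\CC^r$.

From now on $d>0$ and $N=N(d,A)$, and we identify $E$ with the zero section. Let $T$ be the smooth toric surface, not of finite type, with torus coordinates $(z,w)$ and charts $\CC^2$ given by
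\[
x_j=z^{j+1}w^{-1},\qquad y_j=z^{-j}w\qquad(j\in\ZZ).
\]
The function $z=x_jy_j$ vanishes on an infinite chain of $(-2)$-curves $\Theta_j$. Let $\CC^*$ act on $T$ by scaling $w$, and form the associated bundle
\[
b\colon\widetilde W=T\times_{\CC^*}(\CC^r\setminus0)\longrightarrow\PP^{r-1}.
\]
If $\sigma$ is a local holomorphic section of $\CC^r\setminus 0\to\PP^{r-1}$, then $(x_j,y_j,b)$ is a chart of $\widetilde W$ in which $v=w\sigma(b)$. The divisor $\widetilde D=\{z=0\}$ is a chain of $\PP^1$-bundles $\widetilde D_j$ over $\PP^{r-1}$, and its complement is $\CC^*\times(\CC^r\setminus0)$. The map $\gamma$ extends to an automorphism of $\widetilde W$ with $\gamma(\widetilde D_j)=\widetilde D_{j-d}$ and $b\circ\gamma=A\circ b$.

Write $s=-\log|z|$, $t=-\log|v|$ and $\ell=-\log|q|$. The closure $K_0$ of $\{0\le t\le(d+1)s\}$ in $\widetilde W$ is compact, since it is a bundle whose fibre is a union of $d+1$ closed bidiscs. Below, $c$ and $c'$ denote positive constants which may change from line to line.

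\begin{lem}\label{lem:model}
The group generated by $\gamma$ acts freely and properly on $\widetilde W$. Moreover:
\begin{itemize}
\item[(a)] Let $K\subset\widetilde W$ be compact, let $p\in K\setminus\widetilde D$ have $s\gg0$, and put $k=\lfloor s/\ell\rfloor$. Then $\gamma^{-k}p=(z',v')$ satisfies $|q|<|z'|\le1$ and $|v'|\le e^{-cs^2}$, with $c$ independent of $p$.
\item[(b)] If $z_i$ converges in $\CC^*$ and $0\ne v_i\to0$, there are integers $k_i\to\infty$ such that $\gamma^{k_i}(z_i,v_i)\in K_0$ for large $i$.
\end{itemize}
\end{lem}

\begin{proof}
For $k\ge0$, the values of $s$ and $t$ at $\gamma^k(z,v)$ are
\begin{equation}\label{eq:iterate}
s_k=s+k\ell,\qquad t_k=t-dks-\tfrac12d\ell k(k-1)+O(k).
\end{equation}
On $K\setminus\widetilde D$ we have $s\ge-c'$ and $|t|\le c'(1+|s|)$. By \eqref{eq:iterate}, these bounds cannot hold at both $p$ and $\gamma^kp$ once $k$ is large, independently of $p$. Applying this to a compact neighborhood of $K$ proves properness. Freeness follows because $\ZZ$ is torsion-free. For (a), apply \eqref{eq:iterate} to $(z',v')$ to get $-\log|v'|=\frac12d\ell k^2+O(k)$.

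For (b), let $k=k_i$ be the first index with $t_{k+1}<0$. It tends to infinity because $t_0$ does. Then $0\le t_k\le t_{k+1}+ds_k+O(1)\le(d+1)s_k$ for large $i$.
\end{proof}

Put $W=\widetilde W/\langle\gamma\rangle$ and $D=\widetilde D/\langle\gamma\rangle$. Then $D$ is a compact normal crossing divisor with $d$ components $D_1,\dots,D_d$, and $W\setminus D=N\setminus E$. Let $N_\varepsilon\subset N$ be the bundle of $\varepsilon$-balls for a hermitian metric. By Lemma \ref{lem:model}, the sets
\[
W_\varepsilon=(N_\varepsilon\setminus E)\cup D
\]
form a basis of relatively compact neighborhoods of $D$ in $W$.

Let $R\subset D$ be the image of the chain $\Theta_1+\dots+\Theta_d$ in a fibre of $b$. Its homology class does not depend on the fibre, and
\begin{equation}\label{eq:R}
D_i\cdot R=\sum_{j\in\ZZ}\Theta_i\cdot\Theta_j=1-2+1=0.
\end{equation}

\subsection{Extension of the complex structure}\label{subsec:extension}
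Let $M$ be a compact complex manifold and $C\subset M$ a smooth elliptic curve. Suppose we are given identifications $C\cong E$ and $N_{C/M}\cong N(d,A)$, with $d>0$. Choose a smooth tubular neighborhood $\Phi\colon N_\varepsilon\to M$ inducing the identity on $C$ and on its normal bundle. Gluing along $\Phi$ gives a compact smooth manifold
\[
M^\sharp=(M\setminus C)\cup W_\varepsilon,\qquad M^\sharp\setminus D=M\setminus C.
\]

\begin{thm}\label{thm:exchange}
The complex structure of $M\setminus C$ extends to a complex structure on $M^\sharp$ which agrees with that of $W$ at every point of $D$. In particular, $D$ is a normal crossing divisor in $M^\sharp$. Furthermore:
\begin{itemize}
\item[(a)] The compactification $M^\sharp$ of $M\setminus C$ does not depend on $\Phi$.
\item[(b)] Let $P\supset C$ be a complex submanifold of a neighborhood of $C$, such that $N_{C/P}$ corresponds to a non-zero $A$-invariant subspace $V'\subset\CC^r$. Near $D$, the closure of $P\setminus C$ is the complex submanifold $P^\sharp$ obtained by the same construction from $(P,C)$. It meets $D$ in the image of $\widetilde D\cap b^{-1}(\PP(V'))$.
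\end{itemize}
\end{thm}

\begin{proof}
Let $J_0$ be the complex structure of the model and let $J$ be the pullback by $\Phi$ of that of $M$. We lift both to the cyclic cover.

Near a point of $C$, choose holomorphic coordinates $(\zeta,V)$ on $M$ such that $C=\{V=0\}$, $\zeta|_C=z$, and $\dd V$ induces the trivialization $v$ of $N$. Then $\zeta\circ\Phi=z+O(|v|)$ and $V\circ\Phi=v+O(|v|^2)$. Put $\kappa_\rho(z,u)=(z,\rho u)$. By Taylor's theorem,
\[
\big(\zeta\circ\Phi\circ\kappa_\rho,\ \rho^{-1}V\circ\Phi\circ\kappa_\rho\big)
\]
is smooth in $(z,u,\rho)$ up to $\rho=0$, where it equals $(z,u)$. For $\rho>0$ it is a holomorphic chart for $\kappa_\rho^*J$. Hence on the compact set $Q=\{|q|\le|z|\le1,\ |u|=1\}$ we have
\begin{equation}\label{eq:scaling}
|\nabla^m(\kappa_\rho^*J-J_0)|=O(\rho)\qquad\text{for every }m\ge0.
\end{equation}

Now let $p\notin\widetilde D$ be a point with $s\gg0$ in a fixed compact part of a chart $(x,y,b)=(x_j,y_j,b)$. Take $k$ and $\rho=|v'|$ from Lemma \ref{lem:model}(a), and keep these two numbers fixed. The map $\psi=\kappa_\rho^{-1}\circ\gamma^{-k}$ is $J_0$-holomorphic and sends $p$ into $Q$. For a constant $\lambda\neq 0$ it has the form
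\begin{equation}\label{eq:psi}
\psi(x,y,b)=\big(q^{-k}xy,\ \lambda\,x^{dk+j}y^{dk+j+1}A^{-k}\sigma(b)\big).
\end{equation}
Since $A$ is unipotent, $\|A^{\pm k}\|$ grows polynomially in $k$. Since $\psi(p)\in Q$, the modulus $a$ of $\lambda x^{dk+j}y^{dk+j+1}$ at $p$ lies between $k^{-c'}$ and $k^{c'}$. Also $|x|,|y|\ge ce^{-s}$ at $p$, so each differentiation of \eqref{eq:psi} costs a factor $O(ke^s)$. The Jacobian determinant of $\psi$ at $p$ has modulus comparable to $|q|^{-k}a^r$. It follows that the derivatives of order at most $m$ of $\dd\psi$ and $(\dd\psi)^{-1}$ at $p$ are $O(e^{c_ms})$, for constants $c_m$.

Near $p$ we have $J-J_0=\psi^*(\kappa_\rho^*J-J_0)$. By \eqref{eq:scaling} and Lemma \ref{lem:model}(a), in the chart $(x,y,b)$,
\begin{equation}\label{eq:flat}
|\nabla^m(J-J_0)|(p)=O\big(e^{c_ms-cs^2}\big).
\end{equation}
The right hand side decays faster than any power of $|xy|=e^{-s}$. Thus $J-J_0$ extends smoothly by zero across $D$. The Nijenhuis tensor of the extension vanishes on a dense set, so $J$ is integrable by the Newlander--Nirenberg theorem. The local branches of $D$ are $J$-invariant submanifolds meeting transversally, so $D$ is a normal crossing divisor.

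For (a), two tubular neighborhoods differ by a map $g$ with $\kappa_\rho^{-1}g\kappa_\rho=\mathrm{id}+O(\rho)$ on $Q$. Inverting \eqref{eq:psi}, we see that $g$ changes $\log x$, $\log y$ and $b$ at $p$ by $O(k^{c'}\rho)$, which tends to zero. So $g$ extends continuously by the identity of $D$, and so does $g^{-1}$. The extensions are holomorphic by Riemann's theorem.

For (b), we may take $\Phi$ to be the normal exponential map of a metric for which $P$ is totally geodesic. Near $D$, the closure of $P\setminus C$ is then the image of $T\times_{\CC^*}(V'\setminus0)$. This is a smooth submanifold, and it is $J$-invariant by continuity.
\end{proof}

\section{Period domains of del Pezzo pairs and Sakai pairs}

\subsection{Two kinds of anti-canonical pairs}\label{subsec:pairs}
A \emph{del Pezzo pair} $(Y,E)$ of degree $d$ is a weak del Pezzo surface with a smooth curve $E\in|-K_Y|$ such that $E^2=d$. There are ten deformation families, one for each $1\le d\le9$ with $d\ne8$ and two for $d=8$. The latter two have $E^\perp=\langle-8\rangle$ and $E^\perp=\langle-2\rangle$. Put $X=Y\setminus E$, and let $\Omega$ be a $2$-form with a simple pole along $E$. There is an exact sequence
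\begin{equation}\label{eq:seq1}
0\to\ZZ\alpha\oplus\ZZ\beta\to\HH_2(X,\ZZ)\to E^\perp\to0,
\end{equation}
where $\alpha,\beta$ are the tubes over a symplectic basis of $\HH_1(E,\ZZ)$. By moving a plane cubic and the blown-up points on it, Lee and Lin prove the following.

\begin{thm}[{\cite[Theorem 2.6 and its proof]{LL}}]\label{thm:LL}
Let $\varpi\colon\HH_2(X,\ZZ)\to\CC$ be a homomorphism with $\varpi(\alpha)=1$ and $\operatorname{Im}\varpi(\beta)>0$. Then $(Y,E)$ is joined by a path of del Pezzo pairs to a pair carrying a $2$-form whose periods, under parallel transport, are $\varpi$.
\end{thm}

\begin{defn}
A \emph{Sakai pair} $(S,D)$ of length $d$ is a smooth rational surface with a cycle of rational curves $D=D_1+\dots+D_d\in|-K_S|$ such that $D\cdot D_i=0$ for all $i$. For $d=1$, the cycle is an irreducible nodal curve.
\end{defn}

These are the surfaces of multiplicative type $A^{(1)}_{d-1}$ in \cite{Sa}. The initial value spaces of the $q$-Painlev\'e equations are of the form $S\setminus D$. We recall three facts about them.

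First, there is an exact sequence
\begin{equation}\label{eq:seq2}
0\to\ZZ\alpha'\to\HH_2(S\setminus D,\ZZ)\to D^\perp\to0.
\end{equation}
Here $D^\perp$ is the orthogonal complement of all the $D_i$, and $\alpha'$ is the torus around a node, with sign fixed by an orientation of the cycle. Normalize the $2$-form with poles along $D$ by $\int_{\alpha'}\Omega=1$. The \emph{period point} $\chi=\exp(2\pi i\int\Omega)\colon D^\perp\to\CC^*$ is the restriction map to $\operatorname{Pic}^0(D)\cong\CC^*$ \cite[\S3]{Fr}. Reversing the orientation inverts $\chi$. The parameter $q$ of the Painlev\'e equation is $\chi([D])^{\pm1}$.

Second, there are again ten deformation families, one for each $1\le d\le9$ with $d\ne8$ and two for $d=8$ \cite{Sa}, \cite[\S9]{Fr}. Each contains a rational elliptic surface with a section, on which fibrewise inversion reverses the cycle. So orienting the cycles does not create further families.

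Third, we have the Torelli theorem. \emph{Two Sakai pairs are isomorphic if some isometry of their Picard lattices matches the components of the oriented cycles and the period points.} This is the weak Torelli theorem of \cite[Theorem 1.8]{GHK}. That theorem also asks that the isometry preserve the positive cone and the set of effective classes $e$ with $e^2=K_S\cdot e=-1$. Both conditions are automatic here. Indeed, $[D]$ lies in the closure of the positive cone. Moreover $D$ is nef and $(K_S-e)\cdot D<0$, so every such $e$ is effective by Riemann--Roch.

\subsection{Surjectivity of the exchange}\label{subsec:surj}
The loop underlying $\alpha$ determines a uniformization $E=\CC^*/q^\ZZ$ in which it is the unit circle. Normalize $\int_\alpha\Omega=1$. By the residue formula, $q=\exp(2\pi i\int_\beta\Omega)$. Since $E^2=d>0$, Theorem \ref{thm:exchange} applies with $r=1$.

\begin{thm}\label{main1}
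If $(Y,E)$ is a del Pezzo pair of degree $d$, then $(Y^\sharp,D)$ is a Sakai pair of length $d$ with $\chi([D])=q^{\pm1}$. Conversely, every Sakai pair $(S,D')$ with $|\chi([D'])|\ne1$ is of this form. In particular, $S\setminus D'$ is biholomorphic to $Y\setminus E$ for some del Pezzo pair.
\end{thm}

\begin{proof}
(a) We first identify $(Y^\sharp,D)$. As in \eqref{eq:scaling}, the form $\kappa_\rho^*\Phi^*\Omega$ differs on $Q$ by $O(\rho)$ from a fixed non-zero multiple of $\dd z\wedge\dd u/(zu)$. Pulling back by \eqref{eq:psi}, we find that $|\Omega|$ is comparable to $|xy|^{-1}$ near $D$. If $\xi$ is a local holomorphic equation of $D$ in $Y^\sharp$, then $|\xi|$ is comparable to $|xy|$. So $\xi\Omega$ extends holomorphically without zeros, and $D\in|-K_{Y^\sharp}|$. Hence all plurigenera of $Y^\sharp$ vanish. Since $b_1(Y^\sharp)\le b_1(X)=0$, the classification of surfaces shows that $Y^\sharp$ is rational. By \eqref{eq:R}, it is a Sakai pair.

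\smallskip
\noindent(b) We next compare \eqref{eq:seq1} and \eqref{eq:seq2}. The cyclic cover of $N_\varepsilon\setminus E$ is homotopy equivalent to $(\CC^*)^2$, and both $\alpha$ and $\alpha'$ lift to generators of its second homology. We orient $D$ so that $\alpha'=\alpha$. Then
\begin{equation}\label{eq:periods}
D^\perp=\HH_2(X,\ZZ)/\ZZ\alpha,\qquad\chi=\exp\Big(2\pi i\int\Omega\Big).
\end{equation}
As $E^\perp$ is negative definite, $\beta$ generates the radical of $D^\perp$. The class $[D]$ lies in this radical. It is primitive, because it has degree one on a $(-1)$-curve. Thus $\beta=\pm[D]$ and $\chi([D])=q^{\pm1}$.

\smallskip
\noindent(c) Finally, let $(S,D')$ be given, with period point $\chi'$. By (b), $D^\perp/\ZZ[D]\cong E^\perp$. So the ten families of del Pezzo pairs produce ten different families of Sakai pairs, hence all of them. Choose a reference pair $(Y_0,E_0)$ such that $(Y_0^\sharp,D)$ is in the family of $(S,D')$, and write $\beta=\eps[D]$ with $\eps=\pm1$. Orient $D'$ so that $|\chi'([D'])^{\eps}|<1$. Parallel transport gives an isometry $\lambda\colon\operatorname{Pic}(Y_0^\sharp)\to\operatorname{Pic}(S)$ matching the oriented cycles.

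The group $\HH_2(Y_0\setminus E_0,\ZZ)$ is free and $\alpha$ is part of a basis. We can therefore choose a homomorphism $\varpi$ on it with $\varpi(\alpha)=1$ and $\exp(2\pi i\varpi)=\chi'\circ\lambda$. Then $\operatorname{Im}\varpi(\beta)>0$, and Theorem \ref{thm:LL} provides a path $(Y_\tau,E_\tau)$, $0\le\tau\le1$, ending at a pair with periods $\varpi$.

Along this path, the uniformizations, the identifications of the normal bundles and the tubular neighborhoods can be chosen smoothly in $\tau$. The smooth manifolds $Y_\tau^\sharp$ then form a bundle over $[0,1]$ containing the bundle of interiors $Y_\tau\setminus E_\tau$. Composing $\lambda$ with parallel transport in this bundle gives an isometry $\operatorname{Pic}(Y_1^\sharp)\to\operatorname{Pic}(S)$ which matches the oriented cycles. It matches the period points by \eqref{eq:periods}. The Torelli theorem now gives $(Y_1^\sharp,D)\cong(S,D')$.
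\end{proof}

\begin{cor}
The complement of a smooth plane cubic contains three disjoint properly embedded copies of $\CC$ whose complement is biholomorphic to $(\CC^*)^2$.
\end{cor}

\begin{proof}
After blowing up nodes of $D$, the pair $((\PP^2)^\sharp,D)$ is a blow-up of a toric pair at smooth points of the boundary \cite[Proposition 1.3]{GHK}. These points are distinct, because the interior is Stein and so contains no compact curve. Each point adds a copy of $\CC$ to the torus, and the Euler characteristic of the interior is three.
\end{proof}

\section{Compactifications of affine spaces}

This section is devoted to our main theorem.

\begin{thm}\label{main2}
\begin{itemize}
\item[(a)] Let $f\in\CC[x_1,x_2,x_3]$ be a cubic polynomial whose leading form defines a smooth plane curve $C$, and choose a uniformization $C\cong\CC^*/q^\ZZ$ with $|q|<1$. Then $\CC^3$ has a compactification $Z$ with field of meromorphic functions $\CC(f)$. The function $f$ extends to a holomorphic map $Z\to\PP^1$ whose general fibre is the surface of a Sakai pair of length three with $\chi([D])=q^{\pm1}$. The complex manifold $Z$ determines $q$.
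\item[(b)] For every $n\ge4$, there is a compactification $Z$ of $\CC^n$ such that no analytic hypersurface of $Z$ meets $\CC^n$. Every meromorphic function on $Z$ is constant.
\end{itemize}
In both cases $Z$ is not bimeromorphic to a K\"ahler manifold.
\end{thm}

\subsection{Hypersurfaces after the exchange}\label{subsec:hyp}

\begin{defn}
Let $M$ be a smooth projective variety containing $\CC^n$, $n\ge3$, as a Zariski open subset. Let $H$ be a component of $M\setminus\CC^n$ and $C\subset H$ a smooth elliptic curve. We call $(M,H,C)$ \emph{admissible} if
\begin{itemize}
\item $H$ is smooth along $C$, and no other boundary component meets $C$;
\item $L=\OO_M(H)|_C$ has degree $d>0$;
\item $N_{C/H}\otimes L^{-1}$ is unipotent.
\end{itemize}
\end{defn}

For an admissible triple, $N_{C/M}\otimes L^{-1}$ is unipotent as well. Hence $N_{C/M}\cong N(d,A)$ with $r=n-1$, and $N_{C/H}$ corresponds to an invariant hyperplane $V'$. By Theorem \ref{thm:exchange}, the manifold $Z=M^\sharp$ is a compactification of $\CC^n$. Its boundary $\Delta$ consists of $D$, of $H^\sharp$, and of the boundary components of $M$ other than $H$.

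Let $\widehat M$ be the blow-up of $M$ along $C$, with exceptional divisor $F$, and put
\[
\mathcal B=\{g\in\CC[x_1,\dots,x_n]\mid\operatorname{ord}_F(g)\ge0\}.
\]

\begin{prop}\label{prop:hyp}
If an irreducible analytic hypersurface $S\subset Z$ meets $\CC^n$, then $S\cap\CC^n=\{g=0\}$ for an irreducible polynomial $g\in\mathcal B$. Every meromorphic function on $Z$ is a quotient of two elements of $\mathcal B$.
\end{prop}

\begin{proof}
\emph{Step 1: the curve $R$ is homologous to zero.}
Consider the exact sequence
\[
0=\HH_2(\CC^n,\ZZ)\to\HH_2(Z,\ZZ)\to\HH^{2n-2}(\Delta,\ZZ),
\]
whose last map records the intersection numbers with the components of $\Delta$. We have $D_i\cdot R=0$ by \eqref{eq:R}. If we take $R$ over a point outside $\PP(V')$, it is disjoint from $H^\sharp$ and from the remaining components. Hence $[R]=0$.

\smallskip
\emph{Step 2: the intersection of $S$ with $D$.}
Let $\widetilde S$ be the preimage of $S\cap W_\varepsilon$ in $\widetilde W$. The effective divisor $\widetilde S|_{\widetilde D_j}$ has non-negative degree on the fibres of $\widetilde D_j\to\PP^{r-1}$. The sum of any $d$ consecutive such degrees is $S\cdot R=0$, so all of them vanish. Thus $\widetilde S\cap\widetilde D_j$ is the preimage of a hypersurface $B_j\subset\PP^{r-1}$, possibly empty. Since $\widetilde D_j\cap\widetilde D_{j+1}$ is a section over $\PP^{r-1}$, all the $B_j$ equal one set $B$. Invariance under $\gamma$ gives $AB=B$. So $B$ defines a subvariety
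\[
F_B=(\CC^*\times B)/\langle(q,A)\rangle\ \subset\ F=(\CC^*\times\PP^{r-1})/\langle(q,A)\rangle.
\]

\smallskip
\emph{Step 3: the intersection of $S$ with $F$.}
The hypersurface $S\setminus D$ of $M\setminus C$ has dimension $n-1>\dim C$. By the theorems of Remmert--Stein and Chow, its closure in $M$ is algebraic. Hence $S\cap\CC^n=\{g=0\}$ for an irreducible polynomial $g$. Let $\widehat S$ be the closure of this set in $\widehat M$. We claim that $\widehat S\cap F\subset F_B$.

A point $(z_0,b_0)$ of $\widehat S\cap F$ is a limit of points $\Phi(z_i,v_i)\in S\setminus D$ with $z_i\to z_0$, $v_i\to0$ and $[v_i]\to b_0$. By Lemma \ref{lem:model}(b), there are $k_i\to\infty$ such that $p_i=\gamma^{k_i}(z_i,v_i)$ lies in $\widetilde S\cap K_0$. Fix a smooth Riemannian metric on $\widetilde W$. Since $z(p_i)=q^{k_i}z_i$ and $z=x_jy_j$, we have
\[
\operatorname{dist}(p_i,\widetilde D)=O(|q|^{k_i/2}).
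\]
After passing to a subsequence, $p_i$ converges to a point of $\widetilde S\cap\widetilde D$. Both sets are analytic for the complex structure of $Z$. By {\L}ojasiewicz's regular separation theorem \cite[IV.7]{Loj}, there is $\eta>0$ such that
\[
\operatorname{dist}(p_i,\widetilde S\cap\widetilde D)=O\big(\operatorname{dist}(p_i,\widetilde D)^{\eta}\big).
\]
Applying the smooth map $b$ gives $\operatorname{dist}(A^{k_i}[v_i],B)=O(|q|^{\eta k_i/2})$. The map $A^{-k}$ preserves $B$, and its Lipschitz constant on $\PP^{r-1}$ grows only polynomially in $k$. Therefore $\operatorname{dist}([v_i],B)\to0$, and $b_0\in B$ as claimed.

\smallskip
\emph{Step 4: the order of $g$ along $F$.}
A non-zero vector fixed by $A$ defines a subbundle $L\subset N_{C/M}$, and hence a section $E_0\subset F$ with $F\cdot E_0=d$. The Zariski closure of the group generated by $A$ is connected, so each component $B'$ of $B$ is $A$-invariant. The equation of $B'$ is then fixed by $A$. Thus $F_{B'}$ belongs to a multiple of the hyperplane class of $F=\PP(N(0,A))$, and this class has degree zero on $E_0$. It follows that $\widehat S\cdot E_0=0$. The strict transform of $H$ meets $F$ in $F_{\PP(V')}$, so it too has degree zero on $E_0$. The other boundary components do not meet $F$. Hence
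\[
0=\operatorname{div}(g)\cdot E_0=d\cdot\operatorname{ord}_F(g),
\]
and $g\in\mathcal B$.

Finally, a meromorphic function on $Z$ extends from $M\setminus C$ to $M$ by Levi's theorem, so it is rational. Write it as a quotient of coprime polynomials. Each irreducible factor defines a component of its divisor on $Z$, and therefore lies in $\mathcal B$.
\end{proof}

\subsection{Constructions of admissible triples}\label{subsec:construction}
Let $M_0=\PP^n$, let $H_0$ be the hyperplane at infinity, and let $C_0=C\subset H_0$ be a smooth elliptic curve. Put $L=\OO_C(1)$. Let $\Gamma\subset\PP^n$ be a surface which is smooth along $C$ and meets $H_0$ transversally in $C$.

We define inductively $M_{i+1}$ to be the blow-up of $M_i$ along $C_i$, with exceptional divisor $H_{i+1}$, and $C_{i+1}\cong C$ to be the intersection of $H_{i+1}$ with the strict transform of $\Gamma$. Near a point of $C$, choose coordinates $(\zeta,w,u)\in\CC\times\CC\times\CC^{n-2}$ with $H_0=\{w=0\}$ and $\Gamma=\{u=0\}$. Then
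\begin{equation}\label{eq:coords}
(\zeta,\ w,\ u/w^i)
\end{equation}
are coordinates on $M_i$ near $C_i$, and in this chart the whole boundary is $H_i=\{w=0\}$.

The strict transform of $\Gamma$ is isomorphic to $\Gamma$ and transversal to $H_i$. Hence $\OO(H_i)|_{C_i}\cong L$ and $N_{C_i/M_i}\cong N_{C_i/H_i}\oplus L$. The curve $C_{i+1}$ is the section of $H_{i+1}=\PP(N_{C_i/H_i}\oplus L)$ given by the second summand, so
\[
N_{C_i/H_i}\cong N_{C/H_0}\otimes L^{-i}.
\]
We have proved the following.

\begin{lem}\label{lem:admissible}
If $N_{C/H_0}\otimes L^{-\mu}$ is unipotent for some $\mu\ge1$, then $(M_{\mu-1},H_{\mu-1},C_{\mu-1})$ is admissible, with $\widehat M=M_\mu$ and $F=H_\mu$.
\end{lem}

\subsection{Proof of the main theorem}\label{subsec:proof}

\subsubsection{{\bf Dimension three}}
Let $f$ and $C$ be as in Theorem \ref{main2}(a), and let $\Gamma$ be the closure of $\{f=0\}$. Here $N_{C/H_0}=L^3$. Lemma \ref{lem:admissible} applies with $\mu=3$ and $N_{C_2/M_2}=L\oplus L$, so $A=1$. Put $Z=M_2^\sharp$.

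Near a point of $C$ we can take $w$ to be the reciprocal of a linear form and $u=w^3f$. Then the last coordinate in \eqref{eq:coords} on $M_3$ is $f$ itself. The three blow-ups make the base ideal $(u,w^3)$ of $f$ invertible. So $f$ is a morphism $M_3\to\PP^1$, with poles along all boundary components except $F$. On $F=C\times\PP^1$ it is an isomorphism on each ruling. Since every morphism $C\to\mathrm{PGL}(2,\CC)$ is constant, we may identify $f|_F$ with the second projection $b$. It follows that $f$ extends continuously from $M_2\setminus C_2$ to $Z$, by $b$ on $D$. By Riemann's theorem, $f\colon Z\to\PP^1$ is holomorphic.

A general fibre of $f$ in $M_3$ is a smooth cubic surface $Y$ which meets no boundary component except $F$. Any $g\in\mathcal B$ is regular on $Y$, hence constant on it. Therefore $\mathcal B=\CC[f]$. By Proposition \ref{prop:hyp}, the field of meromorphic functions of $Z$ is $\CC(f)$.

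By Theorem \ref{thm:exchange}(b), the corresponding fibre of $Z\to\PP^1$ is $Y^\sharp$. By Theorem \ref{main1}, it carries an anti-canonical cycle of length three whose normal bundle is $q^{\pm1}\in\CC^*$. As this bundle is non-trivial, the cycle is the only anti-canonical divisor of $Y^\sharp$. The manifold $Z$ determines the fibration through its field of meromorphic functions, and so it determines $q$. This proves (a). Note that every $q$ with $0<|q|<1$ occurs.

\subsubsection{{\bf Dimension four}}\label{subsubsec:four}
Let $C\subset H_0=\PP^3$ be the curve given by Proposition \ref{prop:legendrian}, and let $\Gamma$ be the cone over $C$ with vertex at the origin of $\CC^4$. Lemma \ref{lem:admissible} applies with $\mu=2$. Put $Z=M_1^\sharp$.

Take $w=1/x_4$, and take $\zeta$ and $u$ to be functions of the ratios $x_i/x_4$. A polynomial $g$ of degree $k$, with homogeneous parts $g_j$, can be written
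\begin{equation}\label{eq:expansion}
g=\sum_{j=0}^kw^{-j}G_j(\zeta,u),\qquad G_j=g_j/x_4^j.
\end{equation}
On $\widehat M$ we have $u=w^2u'$. This substitution sends the monomials $w^{-j}u^I$ to the pairwise distinct monomials $w^{2|I|-j}(u')^I$. So if $g\in\mathcal B$, the form $g_k$ vanishes to order at least $k/2$ along $C$. Proposition \ref{prop:legendrian} forces $k=0$. Thus $\mathcal B=\CC$, and Proposition \ref{prop:hyp} proves (b) for $n=4$.

\subsubsection{{\bf Higher dimensions}}
Let $n=4+e$ with $e\ge1$, and keep the triple $(M_1,H_1,C_1)$ of \S\ref{subsubsec:four}. Let $M$ be the projective completion of the vector bundle $\OO(H_1)^{\oplus e}$ over $M_1$. This bundle is canonically trivial over $\CC^4$. So $M$ contains $\CC^n$, with coordinates $(x_1,\dots,x_4,y_1,\dots,y_e)$. Let $H\subset M$ be the preimage of $H_1$.

We choose an isogeny $\iota\colon C'\to C_1$ and sections $\varphi_1,\dots,\varphi_e$ of $\iota^*L$ such that
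\begin{itemize}
\item the $\varphi_i$ are linearly independent modulo the pullbacks of $x_1,\dots,x_4$;
\item the map $(\iota,\varphi)\colon C'\to H$ is an embedding.
\end{itemize}
For $e=1$ we take $\iota=\mathrm{id}$, which is possible since $h^0(L)=\deg C\ge5$. For $e\ge2$ we take any $\iota$ with $\deg\iota^*L\ge n$, and general sections. Indeed, the pairs of distinct points of $C'$ with the same image under $\iota$ form a set of dimension at most one. Since $\iota^*L$ is very ample, failing to separate a given pair imposes $e\ge2$ conditions on $\varphi$.

The bundle $N_{C'/H}$ is an extension of $\iota^*N_{C_1/H_1}$ by $(\iota^*L)^{\oplus e}$, and $\OO(H)|_{C'}=\iota^*L$. Hence $(M,H,C')$ is admissible. Put $Z=M^\sharp$. The fibre coordinates of $\OO(H_1)^{\oplus e}$ near $C'$ are $wy_i$. So near a general point of $F=\{w=0\}$ we have coordinates
\[
\zeta,\qquad w,\qquad u'=u/w^2,\qquad y_i'=y_i-\varphi_i(\zeta)/w.
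\]
Consequently $\mathcal B\cap\CC[x]=\CC$ by \S\ref{subsubsec:four}, and $\mathcal B$ is stable under $\partial/\partial y_i=\partial/\partial y_i'$.

Suppose that $\mathcal B\ne\CC$. By differentiating, we find an element $g(x)+\sum a_iy_i$ of $\mathcal B$ of degree exactly one in $y$. The $a_i$ lie in $\mathcal B\cap\CC[x]$, so they are constants, not all zero. Put $u'=y'=0$ and expand $g$ as in \eqref{eq:expansion}. The coefficient of $w^{-1}$ must vanish, that is,
\[
G_1(\zeta,0)+\sum a_i\varphi_i(\zeta)=0.
\]
This contradicts the choice of the $\varphi_i$. Hence $\mathcal B=\CC$, and Proposition \ref{prop:hyp} proves (b).

\subsubsection{{\bf K\"ahler models}}
In each case $Z=M^\sharp$ with $M$ rational. A holomorphic $2$-form on $Z$ extends across the elliptic curve to $M$ by Hartogs' theorem, so it vanishes. A compact K\"ahler manifold bimeromorphic to $Z$ would therefore have $h^{2,0}=0$, and would be projective by Kodaira's theorem. This contradicts (a) and (b), and the proof of Theorem \ref{main2} is complete.\qed

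\begin{rk}
The period theorem also tells us which surfaces occur as fibres in dimension three. Let $(S,D')$ be any Sakai pair of length three with $|\chi([D'])|\ne1$ and with no compact curve in its interior. By Theorem \ref{main1}, it comes from a smooth cubic surface and a smooth hyperplane section. If $f$ is an equation of the affine cubic, then $S$ is the fibre over $0$ of the compactification in Theorem \ref{main2}(a).
\end{rk}

\appendix

\section{Legendrian elliptic curves}\label{app}

We collect here the classical projective geometry used in \S\ref{subsubsec:four}.

\begin{prop}\label{prop:legendrian}
There is a smooth elliptic curve $C\subset\PP^3$ of degree at least five such that
\begin{itemize}
\item[(a)] $N_{C/\PP^3}(-2)$ is unipotent;
\item[(b)] no non-zero form of degree $k>0$ vanishes to order at least $k/2$ along $C$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\theta=x_1\dd x_2-x_2\dd x_1+x_3\dd x_4-x_4\dd x_3\in\HH^0(\PP^3,\Omega^1(2))$ be the contact form. By a theorem of Bryant \cite[Theorem G]{Br}, every compact Riemann surface has a holomorphic embedding in $\PP^3$ on which $\theta$ pulls back to zero. Let $C$ be an elliptic curve embedded in this way. As $\theta$ has no zeros, it induces a surjection $N_{C/\PP^3}\to\OO_C(2)$. By adjunction $\det N_{C/\PP^3}=\OO_C(4)$, so the kernel is also $\OO_C(2)$. This proves (a).

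We claim that $C$ lies on no quadric. A smooth elliptic curve on a quadric is either a plane cubic or a complete intersection of two quadrics \cite[IV.6.4.1 and Exercise V.2.9]{Har}. A plane cubic has normal bundle $\OO(1)\oplus\OO(3)$, which contradicts (a). If $C=\{Q_1=Q_2=0\}$, then $\dd Q_1$ and $\dd Q_2$ span $\HH^0(N^*_{C/\PP^3}(2))$. So $\theta=\dd Q$ along $C$ for some quadric $Q$. The coefficients of both sides are linear forms and $C$ spans $\PP^3$, hence $\theta=\dd Q$ on $\CC^4$. This is impossible since $\dd\theta\ne0$. The claim follows, and in particular $2\deg C=h^0(\OO_C(2))\ge10$.

Suppose that a surface $\Sigma$ of degree $k$ violates (b). A general plane meets $C$ in at least five points, no three of which are collinear. Choose five of them, and let $\Lambda$ be the smooth conic through them. The plane section of $\Sigma$ has multiplicity at least $k/2$ at each of the five points. Since $5k/2>2k$, it contains $\Lambda$ by B\'ezout's theorem. The residual curve has degree $k-2$ and multiplicity at least $(k-2)/2$ at the same points. By induction, the plane section is a multiple of $\Lambda$. Thus the support of $\Sigma$ is a quadric containing $C$, a contradiction.
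\end{proof}

\end{document}
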